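\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\newtheorem{cnstr}[nul]{Construction}
\newtheorem{exm}[nul]{Example}
\newtheorem{qst}{Question}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\UConf}{UConf}
\DeclareMathOperator{\TAQ}{TAQ}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
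\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\et}{\mathrm{et}}

\begin{document}

\title{Nilpotence of $p^k$-torsion in $\E_{2k}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that mod $p$ homology detects the nilpotence of $p^k$-torsion classes in all $\E_n$-ring spectra if and only if $n\ge 2k$. More precisely, at every prime $p$ and every height $h\ge1$, the free $\E_n$-ring with $p^k=0$ is $K(h)$-acyclic exactly when $n\ge 2k$. This interpolates between the Hopkins--Mahowald theorem and the May nilpotence conjecture, and answers the questions of Hahn on the subject. The proof identifies the elements of the Lubin--Tate ring that can vanish in a non-trivial $K(h)$-local $\E_n$-algebra. They form an ideal, which we resolve by a twisted Koszul complex of power operations.
\end{abstract}
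\maketitle

\tableofcontents

\section{Introduction}

Let $p$ be a prime. The two arguments that Nishida \cite{Nishida} gave for nilpotence in the stable stems have grown into two theorems about structured ring spectra. Both are proved in the paper of Mathew, Naumann, and Noel \cite{MNN}.

\begin{thm}[Hopkins--Mahowald; Mathew--Naumann--Noel]\label{Classical}
Let $R$ be a ring spectrum, and let $x\in\pi_*(R)$ have nilpotent image in $H_*(R;\F_p)$. Then $x$ is nilpotent in each of the following cases:
\begin{enumerate}
\item $R$ is an $\E_2$-ring and $px=0$.
\item $R$ is an $\E_\infty$-ring and $p^kx=0$ for some $k$.
\end{enumerate}
\end{thm}

The second statement was conjectured by May. Hahn \cite{Hahn} began the study of what lies between the two, and we adopt his terminology.

\begin{dfn}
The \emph{$k$th May nilpotence criterion} holds for a ring spectrum $R$ if every $x\in\pi_*(R)$ that is killed by $p^k$ and has nilpotent image in $H_*(R;\F_p)$ is nilpotent.
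\end{dfn}

\begin{qst}\label{MainQuestion}
For which $n$ and $k$ does this criterion hold for all $\E_n$-rings?
\end{qst}

Write $R_{n,k}$ for the free $\E_n$-ring with $p^k=0$. Using the nilpotence theorem \cite{DHS}, Hahn showed that the criterion holds for all $\E_n$-rings if and only if $R_{n,k}$ is $K(h)$-acyclic for all $h\ge1$ \cite[Theorem 1.4]{Hahn}. His main theorem, which rests on the work of Cohen, Moore, and Neisendorfer \cite{CMN}, is that for odd $p$ the ring $R_{2k-1,k}$ is not $K(h)$-acyclic for any $h$. He also proved that $R_{2k,k}$ is $K(1)$-acyclic, and that $R_{12,2}$ is $K(2)$-acyclic at $p=2$. Later, Burklund \cite{Burklund} obtained counterexamples that are finite spectra: $\mathbb{S}/p^k$ is an $\E_n$-ring if $p$ is odd and $k\ge n+1$, or if $p=2$ and $k\ge\frac32(n+1)$. For $k\ge2$, we know of no earlier result establishing the criterion for any finite $n$.

We settle Question \ref{MainQuestion}, one height at a time.

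\begin{thm}\label{MainTheorem}
For every prime $p$ and all integers $n,k,h\ge1$,
$$K(h)\wedge R_{n,k}\simeq0\quad\Longleftrightarrow\quad n\ge 2k.$$
\end{thm}

\begin{cor}
The $k$th May nilpotence criterion holds for all $\E_n$-ring spectra if and only if $n\ge2k$.
\end{cor}

Theorem \ref{MainTheorem} also answers Questions 2--5 of \cite{Hahn}. There are non-trivial $K(1)$-local $\E_{2k-1}$-rings with $2^k=0$. There is no non-trivial $K(2)$-local $\E_4$-ring, and so no such $\E_{p^2}$-ring, with $p^2=0$. Hahn's function $f_p(k,h)$, the least $n$ for which $R_{n,k}$ is $K(h)$-acyclic, equals $2k$ for all $p$ and $h$.

We deduce the theorem from a statement about arbitrary elements of the Lubin--Tate ring. Let $E$ be the height $h$ Morava $E$-theory fixed in Section \ref{UniversalSection}, with maximal ideal $\m\subset E_0$ and residue field spectrum $K$. Let $P_w(a)\in E^0(B\Sigma_w)$ be the total power operation, and let $\UConf_w(\R^m)$ be the space of unordered configurations of $w$ points in $\R^m$.

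\begin{thm}\label{IdealTheorem}
There are ideals $\m=J_0\supset J_1\supset\cdots$ of finite index in $E_0$, with
$$J_n\cap\Z_p=(p^{n+1}),$$
such that for $a\in\m$ and $n\ge1$ the following are equivalent:
\begin{enumerate}
\item $a$ vanishes in some non-trivial $K(h)$-local $\E_{2n+1}$-$E$-algebra.
\item $a$ vanishes in some non-trivial $K(h)$-local $\E_{2n}$-$E$-algebra.
\item For every $w\ge1$, $P_w(a)$ maps to zero in $K^0(\UConf_w(\R^{2n+1}))$.
\item $a\in J_n$.
\end{enumerate}
The implication $(4)\Rightarrow(1)$ also holds for $n=0$.
\end{thm}

Here is the plan. Hahn used $P_2$ as an obstruction, and in Section \ref{UniversalSection} we extend his observation to all $P_w$. The series $\sum_w P_w(a)$ behaves like an exponential of $a$. In Section \ref{ExpSection} we use it to define a \emph{right} action on $E_0$ of the ring $\Gamma$ of additive power operations, which generalizes the Verschiebung. The ideal $J_n$ is the image of the operations of positive degree that are $2n$-fold suspensions. Section \ref{CounterexampleSection} constructs algebras in which its elements vanish. In Section \ref{IsogenySection} we show that $E_0/J_n$ has a free resolution of length $h$, and read off from the last term that $p^n\notin J_n$. Section \ref{DetectionSection} shows that configuration spaces detect everything outside $J_n$. We close with a calculation at height two.

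\begin{rmk}
The main inputs are Strickland's theorem on symmetric groups \cite{Strickland}, Rezk's theorem that $\Gamma$ is Koszul \cite{RezkKoszul}, and the cofreeness theorem of Burklund, Schlank, and Yuan \cite{BSY}. The filtration in Lemma \ref{Witt} is the Witt filtration of \cite{BSY}, which has been studied further by Rezk \cite{RezkWitt} and, by means of trace duality, by Taccani \cite{Taccani}. Our use of the bar resolution follows Behrens and Rezk \cite{BR}, whose modular isogeny complex is a relative of the complexes in Section \ref{IsogenySection}. Lemma \ref{Exactness} adapts Hopf algebra arguments of Moore--Smith \cite{MS} and Bousfield \cite{Bousfield}. Power operations twisted by Euler classes were applied to configuration spaces by Brantner, Hahn, and Knudsen \cite{BHK}.
\end{rmk}

\section{Universal torsion algebras and configuration spaces}\label{UniversalSection}

Let $A$ be a $p$-complete $\E_\infty$-ring, and let $a\in\pi_0A$ be such that $1+a$ is a unit. Then $1+a$ determines an $n$-fold loop map $\Omega^nS^{n+1}\to BGL_1(A)$. By Antol\'in-Camarena and Barthel \cite{ACB} (see \cite[\S2]{Hahn}), its Thom spectrum maps to a $p$-complete $\E_n$-$A$-algebra if and only if $a=0$ there. The ring $R_{n,k}$ is the case where $A$ is the $p$-complete sphere and $a=p^k$.

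Fix $h\ge1$ and a formal group of height $h$ over $\F_p$ whose Frobenius satisfies $\mathrm{Fr}^h=\pm p$, such as the Honda formal group. Let $\G$ be its universal deformation over $E_0=\Z_p[[u_1,\dots,u_{h-1}]]$, and let $E$ be the associated Morava $E$-theory. All $E$-modules will be $K(h)$-local, and $\otimes$ denotes their localized smash product over $E$.

Choose an $\E_1$-$E$-algebra $K$ with $\pi_*K=\pi_*E/\m$. For an $E$-module $X$ we put $K_*X=\pi_*(K\otimes X)$, which we view as a $\Z/2$-graded $\F_p$-vector space. This functor is monoidal and detects zero objects. It need not be symmetric monoidal, and we will not assume that it is.

Let $\Sym(x)=\bigoplus_w E\otimes\Sigma^\infty_+B\Sigma_w$ be the free $\E_\infty$-$E$-algebra on a class $x$ of degree $0$. For $a\in E_0$, let $\chi_a:\Sym(x)\to E$ be the $\E_\infty$-map sending $x$ to $a$. Its components are the classes $P_w(a)$.

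\begin{prop}\label{Obstruction}
Suppose $a\in\m$ vanishes in a non-trivial $\E_n$-$E$-algebra $A$. Then $P_w(a)$ maps to zero in $K^0(\UConf_w(\R^{n+1}))$ for all $w\ge1$.
\end{prop}

\begin{proof}
Put $L=E\otimes\Sigma^\infty_+\Omega^{n+1}S^{n+1}$, and let $\iota\in\pi_0L$ be the class of the identity of $S^{n+1}$. The Thom spectrum above is $E\otimes_LE$, formed along $\E_{n+1}$-maps $L\to E$ that send $\iota$ to $1+a$ and to $1$. Since it maps to $A$, the two composites $L\to E\to A$ are homotopic as $E$-module maps.

Precompose with the map from the free $\E_{n+1}$-algebra $\bigoplus_wE\otimes\Sigma^\infty_+\UConf_w(\R^{n+1})$ that sends the generator to $\iota-1$. On the $w$th summand, the two maps to $E$ become $P_w(a)$ and $0$. Hence
$$K\otimes\Sigma^\infty_+\UConf_w(\R^{n+1})\xrightarrow{P_w(a)}K\longrightarrow K\otimes A$$
is null. A non-null map of $K$-modules to $K$ is surjective on homotopy, while $1\ne0$ in $K_0A$. So the first map is null.
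\end{proof}

\section{Power operations and exponentials}\label{ExpSection}

We will use $E$-modules $X=(X_w)_{w\ge0}$ graded by \emph{weight}. Such an $X$ has \emph{finite type} if each $X_w$ is perfect, and is \emph{free} if each $X_w$ is a finite sum of suspensions of $E$. We write $X^\vee$ for the weightwise dual.

A \emph{graded algebra} is a graded $\E_\infty$-$E$-algebra $B$ with $B_0=E$. These form a pointed $\infty$-category, in which the cofiber of $S\to B$ is $B\otimes_SE$ and the suspension is $\Sigma B=E\otimes_BE$. Cofibers preserve finite type. The algebra $\Sigma^mB$ is an $\E_m$-cogroup, so when it has finite type its dual is an $\E_m$-algebra.

For $X$ in positive weights, the free graded algebra $\Sym X$ satisfies $\Sigma\Sym X=\Sym\Sigma X$. The diagonal of $X$ makes it a cocommutative Hopf algebra, compatibly with the cogroup structures on suspensions. Norm maps for finite groups are $K(h)$-local equivalences \cite{HS}. For free $X$, they identify the $\E_\infty$-algebra $(\Sym X)^\vee$ with $\Sym(X^\vee)$. We write $\Sym(y)$ for the free algebra on a class $y$ of degree $0$ and weight $1$, and identify its dual with $\Sym(x)$.

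We need five facts. The first four are due to Ando, Hopkins, Strickland, and Rezk \cite{AHS,Strickland,RezkCong,RezkKoszul}; see \cite[\S2]{BR} for a summary.

\begin{enumerate}
\item[(F1)] Let $\Gamma^q$ be the graded ring of additive power operations on $\pi_{-q}$, and let $\Delta^q$ be the ring of operations on the indecomposables $Q\pi_{-q}$. Operations of degree $r$ multiply weight by $p^r$. If $X$ is free, then so is $\Sym X$. The ring $\pi_*\Sym X$ is polynomial on even classes and exterior on odd classes, and $Q\pi_*\Sym X$ is the free $\Delta^*$-module on $\pi_*X$. Suspension kills decomposables and gives isomorphisms $\Delta^q\cong\Gamma^{q-1}$. The map $\Gamma^q\to\Delta^q$ is bijective for odd $q$, and injective with torsion cokernel for even $q$. We put $\Gamma=\Gamma^0=\bigoplus_r\Gamma[r]$, so that $\Delta^1\cong\Gamma$.

\item[(F2)] The ring $\cO_r=E^0(B\Sigma_{p^r})/(\text{transfers})$ classifies subgroups of $\G$ of order $p^r$. It has source and target maps $s,t:E_0\to\cO_r$, which classify $\G$ and its quotient, and it is finite free over $s$. We have $\Gamma[r]=\Hom_s(\cO_r,E_0)$. This is an $\cO_r$-module, on which $E_0=\Gamma[0]$ acts on the left through $s$ and on the right through $t$. The product of $\Gamma$ is dual to composition of isogenies, the left factor corresponding to the isogeny applied first.

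\item[(F3)] Double suspension and periodicity give a ring endomorphism $\sigma$ of $\Gamma$. On $\Gamma[r]$ it is multiplication by an Euler class $e_r\in\cO_r$, the derivative at the origin of the universal isogeny.

\item[(F4)] The ring $\Gamma$ is Koszul, and in particular generated by $\Gamma[1]$. Let $\Gamma_+$ act by zero on $E_0$. Then $C[j]=\Tor_j^\Gamma(E_0,E_0)$ is concentrated in degree $j$, is finite free over $E_0$, and vanishes for $j>h$. The submodules $C[j]\subset\Gamma[1]^{\otimes j}$ give a subcomplex $\Gamma\otimes_{E_0}C[\bullet]$ of the bar resolution that still resolves $E_0$.

\item[(F5)] The ring $E_0$, with its power operations, is cofree on $\F_p$ \cite[Theorem 3.4]{BSY}; see \cite{RezkCofree} for another proof. That is, $a\mapsto K_0(\chi_a)$ is a bijection from $E_0$ to the set of ring maps $K_0\Sym(x)\to\F_p$.
\end{enumerate}

The ring $\cO_1$ is explicit. In a $p$-typical coordinate, write $[p](z)=zf(z^{p-1})$. Then $\cO_1=E_0[[e]]/f(e)$, where $e$ is a unit multiple of $e_1$. Thus $\cO_1$ is a regular local ring with parameters $e,u_1,\dots,u_{h-1}$, and
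$$p=ee',\qquad \F_p\otimes_s\cO_1=\F_p[e]/e^d,\qquad d=\frac{p^h-1}{p-1},$$
for an element $e'\in\cO_1$. If $h\ge2$, we may choose $u_1$ so that $f(e)=p+u_1e+\cdots$. Then $e'\equiv-u_1$ modulo $e$, so $e$ and $e'$ are distinct primes.

\begin{dfn}
Let $B$ be a suspension of a graded algebra of finite type. We write $\cG(B)$ for the set of group-like elements $g=1+g_1+g_2+\cdots$ of $\prod_wK_0(B_w)$, pointed by $1$.
\end{dfn}

The element $\Exp(y)=\sum_wP_w(1)$ of $\prod_w\pi_0\Sym(y)_w\cong\prod_wE^0(B\Sigma_w)$ is group-like, because it corresponds to the ring map $\chi_1$. For a class $z$ of degree $0$ and positive weight in a graded algebra, let $\Exp(z)$ be the image of $\Exp(y)$ under $y\mapsto z$, rescaling the weight of $y$ as needed. Then
$$\Exp(z)=1+z+\cdots,\qquad\Exp(z+z')=\Exp(z)\Exp(z'),\qquad\Exp(ay)=\sum_wP_w(a).$$
If $z$ is primitive in $\pi_0\Sym X$, with $X$ free, then $\Exp(z)$ is group-like.

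For free $X$, the elements of $\cG(\Sym X)$ are the degree-preserving ring maps $K_*\Sym(X^\vee)\to K_*$. These kill odd classes, and $\Sym$ takes sums to tensor products. So (F5) gives an isomorphism of groups
$$\Exp:\prod_w\pi_0X_w\xrightarrow{\ \cong\ }\cG(\Sym X).$$

\begin{cnstr}
For $a\in E_0$ and $\gamma\in\Gamma[r]$, the class $a\gamma(y)$ is primitive. Hence there is a unique $a\cdot\gamma\in E_0$ with
$$\Exp(a\gamma(y))\equiv\Exp((a\cdot\gamma)y)\pmod{\m}.$$
This is additive in both variables, and is ordinary multiplication if $r=0$. Substituting $\gamma'(y)$ for $y$ shows that $(a\cdot\gamma)\cdot\gamma'=a\cdot(\gamma\gamma')$. We thus obtain a right $\Gamma$-module $N$ with underlying $E_0$-module $E_0$. Let $N_n$ be its restriction along $\sigma^n$, and define an ideal
$$J_n=N\cdot\sigma^n(\Gamma_+)=1\cdot\big(e^n\Gamma[1]\big)\subset E_0.$$
\end{cnstr}

Let $W^r\subset E_0$ consist of those $a$ for which $P_w(a)\equiv0$ modulo $\m$ whenever $0<w<p^r$. It is an ideal, since $\Exp$ is exponential and $P_w$ is multiplicative.

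\begin{lem}\label{Witt}
The map $\gamma\mapsto1\cdot\gamma$ induces an isomorphism $\F_p\otimes_s\Gamma[r]\cong W^r/W^{r+1}$. Moreover, $W^1=J_0=\m$, $pW^1\subset W^2$, and $p^{n+1}\in J_n$ for all $n\ge0$.
\end{lem}

\begin{proof}
The lowest non-zero term of positive weight in a group-like element is primitive. The primitives of $\pi_0\Sym(y)$ are dual to the indecomposables of $\pi_0\Sym(x)$, which are free over $E_0$. Hence the primitives of $K_0\Sym(y)$ are $\F_p\otimes_s\Gamma$, and they lie in weights $p^r$. Taking leading terms therefore embeds $W^r/W^{r+1}$ in $\F_p\otimes_s\Gamma[r]$. As $\Exp(\gamma(y))=1+\gamma(y)+\cdots$, this embedding has the stated inverse. We also see that $W^1=\m$, and $\Exp(pay)=\Exp(ay)^p$ gives $pW^1\subset W^2$.

It follows that $J_0\subset\m\subset J_0+W^r$ for all $r$. The ideals $W^r$ have finite index, and have zero intersection by (F5). Since $E_0$ is compact, some $W^r$ lies in $\m^2$. So $J_0=\m$ by Nakayama's lemma. Finally, $p=ee'$ gives $p^nJ_0\subset J_n$.
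\end{proof}

\begin{lem}\label{Additive}
Let $q\ge1$. For free $X$, the group $\cG(\Sigma^q\Sym X)$ is an additive functor of the weight-graded $\Delta^*$-module $Q\pi_*\Sym X$. Suppose that $X$ has finite rank and is concentrated in odd degrees. Then this functor vanishes if $q$ is even, and it is $N_n\otimes_\Gamma Q\pi_{-1}\Sym X$ if $q=2n+1$.
\end{lem}

\begin{proof}
Every $\Delta^*$-linear map $Q\pi_*\Sym X'\to Q\pi_*\Sym X$ lifts to a map $\Sym X'\to\Sym X$. Its suspension does not depend on the lift, because suspension kills decomposables. Sums of maps suspend to convolutions, which act on group-like elements by products. This proves the first claim. For the second, note that an element $\gamma\in\Delta^1\cong\Gamma$ suspends $2n+1$ times to $\sigma^n(\gamma)$, and apply the definition of $N$.
\end{proof}

\section{Counterexamples at every prime}\label{CounterexampleSection}

\begin{prop}\label{Existence}
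Let $n\ge0$ and $a\in J_n$. Then $a$ vanishes in a non-trivial $K(h)$-local $\E_{2n+1}$-$E$-algebra.
\end{prop}

\begin{proof}
Put $m=2n+2$, and place $M=\Sigma^{-m}E$ in weight $1$. Let $M'$ be the weight $p$ part of $\Sym M$, and put $X=\Sigma^mM'$. Suspending the map $\Sym M'\to\Sym M$ gives a map of $\E_m$-cogroups
$$\alpha:\Sym X\longrightarrow\Sym(y).$$
By (F1), the first two suspensions carry $\pi_{-m}M'$ onto $\Gamma^{2n}[1]$. Hence $\alpha$ carries $\pi_0X$ onto $\sigma^n(\Gamma[1])y$. As $a\in J_n$, there is a $\xi\in\pi_0X$ with $\alpha(\Exp\xi)\equiv\Exp(ay)$ modulo $\m$.

Dualize and forget weights. We obtain an $\E_m$-algebra map
$$\chi':\Sym(x)\xrightarrow{\alpha^\vee}\Sym(X^\vee)\xrightarrow{\ \xi\ }E$$
that agrees with $\chi_a$ on $K_0$. It sends $x$ to $0$, since $\Sym(X^\vee)$ vanishes in weight $1$. The relative tensor product
$$A=E\otimes_{\Sym(x)}E,$$
formed along $\chi_a$ and $\chi'$, is an $\E_{m-1}$-$E$-algebra in which $a=\chi_a(x)=\chi'(x)=0$.

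There is a multiplicative bar spectral sequence
$$\Tor^{K_0\Sym(x)}(\F_p,\F_p)\Longrightarrow K_*A.$$
The ring $K_0\Sym(x)$ is polynomial, and it acts on both copies of $\F_p$ through the same map. So the $E^2$-page is an exterior algebra on classes of filtration $1$. The spectral sequence collapses, and $A\ne0$.
\end{proof}

\begin{cor}\label{LowerBound}
For all $p$, $k$, and $h$, the ring $R_{2k-1,k}$ is not $K(h)$-acyclic.
\end{cor}

\begin{proof}
By Lemma \ref{Witt}, $p^k\in J_{k-1}$. So $R_{2k-1,k}$ maps to a non-trivial $K(h)$-local ring.
\end{proof}

\section{Isogenies and a resolution of \texorpdfstring{$E_0/J_n$}{E0/Jn}}\label{IsogenySection}

Let $\cC_n=N_n\otimes_\Gamma(\Gamma\otimes_{E_0}C[\bullet])$. This is a complex of right $E_0$-modules
$$0\to C[h]\to\cdots\to C[1]\to C[0]=E_0$$
that computes $\Tor^\Gamma_*(N_n,E_0)$. In particular, $H_0(\cC_n)=E_0/J_n$. The goal of this section is the following.

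\begin{thm}\label{Resolution}
For every $n\ge0$, the ring $E_0/J_n$ is finite, the complex $\cC_n$ is a free resolution of it, and $p^n\notin J_n$.
\end{thm}

We regard $\G$ as a $p$-divisible group over $\Spec E_0$. By way of $t$, the scheme $\Spec\cO_r$ classifies isogenies of degree $p^r$ with \emph{target} $\G$. Indeed, such isogenies correspond to subgroups of the Cartier dual, so they are classified by a projective $E_0$-scheme. Its closed fiber has one geometric point, namely $\mathrm{Fr}^r$, so it is finite and local. By Lubin--Tate theory it has the same Artinian points as $\Spec\cO_r$. The same reasoning applies to $s$.

In particular $t$ is finite. A finitely generated $\cO_r$-module is therefore free over $t$ if and only if it has depth $h$, that is, if and only if it is free over $s$. This applies to $\cO_r$, $\Gamma[r]$, and $C[r]$.

\begin{cnstr}\label{Lines}
Let $\Omega$ be an algebraically closed field. We denote a point $E_0\to\Omega$ and its $p$-divisible group by the same letter $G$, and write $N_G$ for the fiber of $N$ there. The vector space $\Gamma[r]\otimes_t\Omega$ splits into summands $\Gamma_\pi$, indexed by the isogenies $\pi:G'\to G$ of degree $p^r$.

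Suppose that $\pi$ is \'etale. \'Etale covers lift uniquely along nilpotent thickenings, so $t$ is \'etale at $\pi$. Hence $\cO_r$ is regular at $\pi$, its dualizing module $\Gamma[r]$ is invertible there, and $\Gamma_\pi$ is a line. For composable \'etale isogenies, the product
$$\Gamma_{\pi'}\otimes_\Omega\Gamma_\pi\longrightarrow\Gamma_{\pi\pi'}$$
is an isomorphism. Indeed, it is the trace of the finite map that composes isogenies, taken on a sheet where that map is \'etale. The action of $\Gamma$ on $N$ gives maps of lines
$$N_{G'}\otimes_\Omega\Gamma_\pi\longrightarrow N_G,$$
compatible with composition.
\end{cnstr}

We will show that these last maps are isomorphisms. Let $\Psi\in\Gamma[h]$ be the ring map $\cO_h\to E_0$ that classifies $\G[p]$. Since $\pm[p]$ lifts $\mathrm{Fr}^h$, the maps $s$ and $t$ agree at this point. So $\Psi$ acts on algebras as an $E_0$-linear ring endomorphism. It is central in $\Gamma$, because $[p]$ commutes with all isogenies.

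\begin{lem}\label{Psi}
We have $1\cdot\Psi=p^h$.
\end{lem}

\begin{proof}
The ring $\bigoplus_w\pi_0\Sym(y)_w$ has two $E_0$-algebra endomorphisms: the operation $\Psi$, and the substitution $y\mapsto\Psi(y)$. They agree on $\Gamma y$, since $\Psi$ is central. By (F1), the ring is torsion-free and is rationally generated by $\Gamma y$, so the endomorphisms coincide.

Modulo the maximal ideal of $\cO_h$, the total power operation $P_{p^h}$ is the $p^h$th power. Hence $\Psi(b)\equiv b^{p^h}$ modulo $\m$, and
$$\Exp(\Psi(y))=\Psi(\Exp(y))\equiv\Exp(y)^{p^h}=\Exp(p^hy).\qedhere$$
\end{proof}

Since $\cO_1$ is regular, both $\Gamma[1]$ and $\Hom_t(\cO_1,E_0)$ are free of rank one over it. Choose generators $\gamma_0$ and $\lambda$. The map $\gamma\mapsto1\cdot\gamma$ is $t$-linear, so there is a $c\in\cO_1$ with
$$1\cdot(b\gamma_0)=\lambda(cb)\qquad\text{for all }b\in\cO_1.$$
For an \'etale isogeny $\pi$ of degree $p$, the map $N_{G'}\otimes\Gamma_\pi\to N_G$ is non-zero exactly when $c(\pi)\ne0$.

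\begin{prop}\label{EtaleInvertible}
The element $c$ is a unit times a power of $e$. Consequently, for every $n\ge 0$ and every \'etale isogeny $\pi:G'\to G$, the map $(N_n)_{G'}\otimes\Gamma_\pi\to(N_n)_G$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\pi:G'\to G$ be an isogeny of degree $p$ in characteristic $0$, and factor $[p]:G\to G$ as $\pi\pi'$. By Lemma \ref{Psi}, the map of lines attached to $[p]$ is non-zero. It factors through the map attached to $\pi$, so $c(\pi)\ne0$. Thus $c$ divides a power of $p$. This proves the first claim for $h=1$.

For $h\ge2$, unique factorization in $\cO_1$ shows that $c$ is a unit times a monomial in $e$ and $e'$. If $e'$ divided $c$, then $J_1=\lambda(ce\,\cO_1)$ would lie in $pE_0$. By Lemma \ref{Witt}, the image of $pE_0$ in $W^1/W^2$ has dimension at most $1$. The same lemma identifies the image of $J_1$ with $e\,\F_p[e]/e^d$, of dimension $d-1\ge2$. So $e'$ does not divide $c$.

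Passing from $N$ to $N_n$ multiplies $c$ by a unit times $e^n$, and $e$ does not vanish at \'etale isogenies. This proves the second claim in degree $p$. Every \'etale isogeny is a composite of ones of degree $p$, so the general case follows.
\end{proof}

\begin{prop}\label{Punctured}
The complex $\cC_n\otimes_{E_0}\Omega$ is acyclic at every geometric point $E_0\to\Omega$ away from the closed point.
\end{prop}

\begin{proof}
Suppose that the formal group has height $j<h$ at the given point. With $u_0=p$, let $\hat E$ be the completion of $E_0[u_j^{-1}]$ at $(u_0,\dots,u_{j-1})$. Isogenies preserve the height strata, so $\hat E\otimes_s\cO_r=\cO_r\otimes_t\hat E$. Hence $\hat\Gamma=\Gamma\otimes_{E_0}\hat E$ is a ring, which acts on $\hat N=N_n\otimes_{E_0}\hat E$. We must show that $\Tor_*^{\hat\Gamma}(\hat N,\Omega)=0$, where operations of positive degree act by zero on $\Omega$.

Along this stratum, finite subgroups have connected--\'etale sequences. The orders of the connected and \'etale parts give a bigrading $\hat\Gamma=\bigoplus\hat\Gamma[a,b]$. Every isogeny factors uniquely as one with connected kernel followed by an \'etale one, so multiplication gives an isomorphism
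$$\Gamma^\circ\otimes_{\hat E}\Gamma^{\et}\cong\hat\Gamma,\qquad\text{where }\ \Gamma^\circ=\bigoplus_a\hat\Gamma[a,0],\quad\Gamma^{\et}=\bigoplus_b\hat\Gamma[0,b].$$
We view $\Gamma^{\et}$ as a subring of $\hat\Gamma$ and $\Gamma^\circ$ as a quotient ring. Then $\hat\Gamma$ is flat as a right $\Gamma^{\et}$-module. For any $\hat E$-module $L$, with $\Gamma^{\et}_+$ acting by zero, we get
$$\Tor_*^{\hat\Gamma}(\hat N,\Gamma^\circ\otimes_{\hat E}L)\cong\Tor_*^{\Gamma^{\et}}(\hat N,L).$$
The bar resolution of $\Omega$ over $\Gamma^\circ$ has terms $\Gamma^\circ\otimes L$ with $L=(\Gamma^\circ_+)^{\otimes l}\otimes\Omega$. Each such $L$ is a sum of finite-dimensional modules over finite $\Omega$-algebras. It is therefore built by sums and extensions from copies of $\Omega$, on which $\hat E$ acts through various geometric points of height $j$. So it suffices to show that $\Tor_*^{\Gamma^{\et}}(\hat N,\Omega)=0$ at each such point $G$.

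\'Etale isogenies into $G$ correspond to the subgroups of finite index in the Tate module $\Lambda\cong\Z_p^{h-j}$ of $G(\Omega)$. By Construction \ref{Lines}, the normalized bar complex $\hat N\otimes(\Gamma_+^{\et})^{\otimes l}\otimes\Omega$ is a sum of lines, one for each chain $\Lambda\supsetneq\Lambda_1\supsetneq\dots\supsetneq\Lambda_l$. By Proposition \ref{EtaleInvertible}, the action of $\Gamma$ identifies each line with $(N_n)_G$. These identifications are compatible with the face maps, which delete one $\Lambda_i$.

The bar complex is thus the augmented chain complex, with constant coefficients, of the poset of proper subgroups of finite index in $\Lambda$. This poset is non-empty because $j<h$, and it is closed under intersection. Hence it is contractible.
\end{proof}

\begin{lem}\label{Top}
The class $e_h$ acts on $C[h]$ as a multiple of $p$.
\end{lem}

\begin{proof}
The degree $h$ part of the bar complex computing $\Tor^\Gamma(E_0,E_0)$ is a complex of $\cO_h$-modules. Extend scalars along $s$ to an algebraic closure of the fraction field of $E_0$. The complex then splits over the subgroups $V\subset(\mathbb{Q}_p/\Z_p)^h$ of order $p^h$. Up to a shift, the summand at $V$ computes the reduced homology of the poset of proper non-zero subgroups of $V$. If $pV\ne0$, then $V'\le V'+pV\ge pV$ contracts this poset.

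So only $V=\G[p]$ contributes. As $C[h]$ is torsion-free, $\cO_h$ acts on it through $\Psi:\cO_h\to E_0$. By (F3), $\Psi(e_h)$ is a unit multiple of the derivative $p$ of $[p]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Resolution}]
The complex $\cC_n$ consists of finite free modules in degrees $0,\dots,h$. Its homology has finite length by Proposition \ref{Punctured}. Since $E_0$ has depth $h$, the acyclicity lemma of Peskine and Szpiro \cite[I.1.8]{PS} shows that $\cC_n$ is exact in positive degrees.

Applying $\sigma^n$ to each tensor factor of $C[j]\subset\Gamma[1]^{\otimes j}$ defines a chain map $\cC_n\to\cC_0$. It lifts the surjection $E_0/J_n\to E_0/J_0=\F_p$, and on $C[j]$ it is multiplication by $e_j^n$. By Lemma \ref{Top}, it is divisible by $p^n$ in the top degree $h$. Hence the map
$$\F_p\cong\Ext^h_{E_0}(\F_p,E_0)\longrightarrow\Ext^h_{E_0}(E_0/J_n,E_0)$$
has image in the multiples of $p^n$. This map is injective, because $\Ext_{E_0}^{h-1}(-,E_0)$ vanishes on modules of finite length. So $p^n$ does not annihilate $E_0/J_n$.
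\end{proof}

\section{Detection by configuration spaces}\label{DetectionSection}

It remains to prove the following.

\begin{prop}\label{Detection}
Let $n\ge1$ and $a\in E_0$. If $P_w(a)$ maps to zero in $K^0(\UConf_w(\R^{2n+1}))$ for all $w\ge1$, then $a\in J_n$.
\end{prop}

We will assemble the cochains on these configuration spaces into a graded algebra, and follow $\Exp(ay)$ through a cell decomposition of it. The first two lemmas describe the effect of attaching cells.

\begin{lem}\label{HopfLemma}
Let $S=\Sym X$, with $X$ free and even. Let $S\to A$ be a map of commutative and cocommutative bialgebras in the homotopy category of graded modules of finite type, with $A_0=E$. Put $H=K_0S$ and $D=K_*A/H_+K_*A$.
\begin{enumerate}
\item A group-like element of $\prod_wK_0A_w$ with image $1$ in $\prod_wD_w$ comes from $\cG(S)$.
\item The algebra $\Tor^H(K_*A,\F_p)$ is generated by $\Tor_0=D$ and classes in $\Tor_1$ of odd total degree.
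\end{enumerate}
\end{lem}

\begin{proof}
Every element of $H$ lifts to $\pi_0S$, and so acts through an $E$-module self-map of $A$. It follows, even at $p=2$, that $H$ acts centrally and that $K_*A$ is an $H$-module coalgebra. The image $\bar H$ of $H$ in $K_*A$ is a quotient Hopf algebra of $H$. By Milnor and Moore \cite[4.4]{MM}, there is an isomorphism $K_*A\cong\bar H\otimes D$ of $\bar H$-modules and $D$-comodules.

A group-like element as in (1) is $D$-coinvariant, so its components lie in $\bar H$. It is then a ring map $\bar H^\vee\to\F_p$, which we must extend to $H^\vee$. Let $H^\vee(w)$ be the sub-Hopf algebra generated by $\bar H^\vee$ and the elements of weight at most $w$. The map $\Spec H^\vee(w)\to\Spec H^\vee(w-1)$ is a torsor under a group scheme of finite type over $\F_p$. That group scheme is connected, since its ring of functions is a connected graded algebra. By Lang's theorem, rational points lift at each stage. This proves (1).

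For (2), let $H'\subset H$ be the Hopf kernel of $H\to\bar H$. Then $H$ is free over $H'$, and $\bar H=H\otimes_{H'}\F_p$. Since $H'$ is a domain, Borel's structure theorem shows that it is polynomial. As $K_*A$ is free over $\bar H$,
$$\Tor^H(K_*A,\F_p)\cong D\otimes\Tor^{H'}(\F_p,\F_p).$$
The second factor is exterior on the suspensions of the even generators of $H'$.
\end{proof}

\begin{lem}\label{Exactness}
Let $S\to B\to B'$ be the $m$-fold suspension, with $m\ge2$, of a cofiber sequence of graded algebras of finite type whose first term is $\Sym$ of a free module. Then every element of $\cG(B)$ that maps to $1$ in $\cG(B')$ comes from $\cG(S)$.
\end{lem}

\begin{proof}
Write $S=\Sym X$. We may attach the even part of $X$ first and the odd part afterwards. So it suffices to treat the cases where $X$ is even and where $X$ is odd.

Suppose that $X$ is even. By Lemma \ref{HopfLemma}(2), the multiplicative bar spectral sequence for $K_*(B\otimes_SE)$ is generated in filtrations $0$ and $1$, so it collapses. Hence $D\to K_*B'$ is injective, and Lemma \ref{HopfLemma}(1) applies.

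Suppose that $X$ is odd, so that $S'=\Sigma S$ is free on even classes. The algebra $B$ is the totalization of the Amitsur complex
$$B'^{\,\otimes_B(\bullet+1)}\simeq B'\otimes S'^{\,\otimes\bullet}.$$
This converges in finitely many steps in each weight, because the fiber of $B\to B'$ lies in positive weights. The whole diagram is an $m$-fold suspension, so its dual is a simplicial $\E_m$-algebra. The dual of the coaction $B'\to B'\otimes S'$ is an algebra map, and is therefore multiplication through $S'^\vee\to B'^\vee$. We obtain a multiplicative spectral sequence
$$\Tor^{K_0S'^\vee}(K_*B'^\vee,\F_p)\Longrightarrow K_*B^\vee.$$
It collapses by Lemma \ref{HopfLemma}(2), applied to $S'^\vee\to B'^\vee$. Moreover, the algebra $K_*B^\vee$ is generated by the image of $K_*B'^\vee$ together with classes of odd degree.

An element $g\in\cG(B)$ defines a degree-preserving ring map $K_*B^\vee\to K_*$. This uses only that $K_*$ is monoidal and that $B$ is homotopy cocommutative. The map kills odd classes. If $g$ maps to $1$ in $\cG(B')$, it also kills the positive weight part of the image of $K_*B'^\vee$. Hence $g=1$.
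\end{proof}

Now put $m=2n+1$, and place $M=\Sigma^{-m}E$ in weight $1$. Let $T=E\oplus M$ be the trivial square-zero graded algebra.

\begin{lem}\label{Configurations}
In weight $w$, the map $\Sym(y)=\Sigma^m\Sym M\to\Sigma^mT$ is the restriction map
$$E^{B\Sigma_w}\longrightarrow E^{\UConf_w(\R^m)}.$$
\end{lem}

\begin{proof}
Let $Y$ be a pointed space, and let $Y^{(w)}$ be the quotient of $Y^{\wedge w}$ by its fat diagonal. The weight $w$ part of the pointed tensor $Y\otimes T$ is $(Y^{(w)}\wedge M^{\otimes w})_{h\Sigma_w}$, and the map from $Y\otimes\Sym M$ is induced by $Y^{\wedge w}\to Y^{(w)}$. This is clear for finite pointed sets, and follows in general by geometric realization; compare \cite{Kuhn}.

For $Y=S^m$, the space $Y^{(w)}$ is the one-point compactification of the ordered configuration space $U\subset\R^{mw}$. Equivariant Atiyah duality identifies $Y^{\wedge w}\wedge M^{\otimes w}\to Y^{(w)}\wedge M^{\otimes w}$ with the unit $E\to E^U$. Take homotopy orbits and apply the norm equivalences.
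\end{proof}

Let $T_\bullet\to T$ be the bar resolution of $T$. Thus $T_j=\Sym X_j$, where $X_0=M$ and $X_{j+1}$ is the positive weight part of $\Sym X_j$. Each $X_j$ is free by (F1). The degeneracies are induced by split inclusions of these modules. So $X_j$ is the sum of its degenerate part and a free module $\bar X_j$, which lies in weights greater than $j$. Put $U_j=\Sym\bar X_j$.

The skeleta $T^j$ of $|T_\bullet|\simeq T$ have finite type. They begin with $T^0=U_0=\Sym M$, and fit into cofiber sequences
$$\Sigma^{j-1}U_j\xrightarrow{\alpha_j}T^{j-1}\longrightarrow T^j\xrightarrow{\rho_j}\Sigma^jU_j.$$
Let $\rho_0$ be the identity. As for any skeletal filtration, after suspension the composites $\rho_{j-1}\alpha_j$ are, up to sign, the differentials of the normalized complex of $T_\bullet$.

\begin{lem}\label{Skeleta}
\begin{enumerate}
\item For $q\ge1$, the normalized complex $\cG(\Sigma^qU_\bullet)$ is exact in positive degrees. For $q=m$, the boundaries in degree $0$ are the elements $\Exp(ay)$ with $a\in J_n$.
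\item For large $l$, the map $T^0\to T^l$ factors through $T$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue as in \cite[\S3]{BR}. The map $\pi_*T_\bullet\to\pi_*T$ is a simplicial resolution by free strictly graded-commutative algebras. The target is itself such a free algebra, being exterior on one odd class. Its higher Andr\'e--Quillen homology therefore vanishes, and $Q\pi_*U_\bullet$ is a resolution of $\pi_*M$ by free weight-graded $\Delta^*$-modules.

Positive degree operations act by zero on $\pi_*M$, for reasons of weight. So this resolution is chain homotopy equivalent to the Koszul resolution (F4), placed in odd degrees with $C[j]$ in weight $p^j$. The equivalence may be taken to be the identity in homological degree $0$. By Lemma \ref{Additive}, $\cG(\Sigma^qU_\bullet)$ is contractible for even $q$, and is homotopy equivalent to $\cC_i$ for $q=2i+1$. Now (1) follows from Theorem \ref{Resolution}.

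The same resolution identifies the $E^2$-page of the spectral sequence for $\TAQ(T)=|X_\bullet|$ with a shift of $\Tor^\Gamma(E_0,E_0)$. By (F4), $\TAQ(T)$ vanishes in weights greater than $p^h$. A graded algebra can be built by attaching, successively in each weight $w$, the cells $\TAQ_w$. Hence $T$ is obtained from $T^0$ by attaching cells of weight at most $p^h$. For $l\ge p^h$, the map $T^l\to T$ is an equivalence in those weights. It therefore has a section under $T^0$, which proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Detection}]
Let $g_j\in\cG(\Sigma^mT^j)$ be the image of $\Exp(ay)$. By hypothesis and Lemma \ref{Configurations}, $\Exp(ay)$ maps to $1$ in $\cG(\Sigma^mT)$. By Lemma \ref{Skeleta}(2), $g_l=1$ for large $l$.

Suppose that $g_j=1$ for some $j\ge1$. By Lemma \ref{Exactness}, there is an element $v\in\cG(\Sigma^{m+j-1}U_j)$ with
$$g_{j-1}=(\Sigma^m\alpha_j)(v).$$
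If $j\ge2$, then $\Sigma^m\rho_{j-1}$ takes $g_{j-1}$ to $1$, because $g_{j-1}$ comes from $T^0$. Thus $v$ is a cycle in $\cG(\Sigma^{m+j-1}U_\bullet)$. By Lemma \ref{Skeleta}(1) it is a boundary, so it lies in the image of $\Sigma^{m-1}(\rho_j\alpha_{j+1})$. But $(\Sigma\alpha_j)\rho_j$ is null, being a composite of consecutive maps in a Puppe sequence. Hence $g_{j-1}=1$.

Descending from $l$, we find that $g_1=1$. The case $j=1$ of the displayed equation then says that $g_0=\Exp(ay)$ is a boundary. By Lemma \ref{Skeleta}(1), $a\in J_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IdealTheorem}]
The statements about the ideals $J_n$ are contained in Lemma \ref{Witt} and Theorem \ref{Resolution}. The implication $(1)\Rightarrow(2)$ is immediate. The implications $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(1)$ are Propositions \ref{Obstruction}, \ref{Detection}, and \ref{Existence}.
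\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
If $n<2k$, then $R_{n,k}$ maps to $R_{2k-1,k}$ as a ring, so it is not $K(h)$-acyclic by Corollary \ref{LowerBound}.

If $n\ge2k$, then $L_{K(h)}(E\wedge R_{n,k})$ is an $\E_{2k}$-$E$-algebra in which $p^k=0$. Since $p^k\notin J_k$, it is trivial by Theorem \ref{IdealTheorem}. The spectrum $K(h)\wedge E$ is a non-empty sum of suspensions of $K(h)$, so $K(h)\wedge R_{n,k}\simeq0$.
\end{proof}

\section{The ideals at height two}

We end by making Theorem \ref{IdealTheorem} explicit in the setting of \cite[\S7]{Hahn}. Let $p=h=2$, and take the formal group of the elliptic curve $Y^2+Y=X^3$ over $\F_2$, for which $\mathrm{Fr}^2=-2$. Rezk's formulas \cite{RezkTwo} give
$$\cO_1=\Z_2[[u_1]][z]/(z^3-u_1z-2),\qquad t(u_1)=u_1^2+3z-u_1z^2,$$
where $z$ is a unit multiple of $e$.

\begin{exm}
Put $z'=u_1-z^2$ and $b=t(u_1)$. Then $zz'=-2$ and $b=z+z'^2$. The elements $1,z',z'^2$ form a basis of $\cO_1$ over $t$, and we may take $\lambda$ to be the coefficient of $z'^2$. From $z^2=bz+2z'$ and $z^3=bz^2-4$ we find
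$$\lambda(1)=0,\quad\lambda(z)=-1,\quad\lambda(z^2)=-u_1,\quad\lambda(z^3)=-u_1^2,\quad\lambda(z^4)=4-u_1^3.$$
For $i\ge2$, the ideal $\lambda(z^i\cO_1)$ is generated by $\lambda(z^i)$, $2\lambda(z^{i-1})$, and $4\lambda(z^{i-2})$. For $i\le1$ it is the unit ideal. Since $J_0=\m$, Proposition \ref{EtaleInvertible} forces $c$ to be a unit times $z^2$. Therefore
$$J_1=(u_1^2,\ 2u_1,\ 4),\qquad J_2=(u_1^3-4,\ 2u_1^2,\ 4u_1).$$
In particular, $u_1^3=4$ in some non-trivial $K(2)$-local $\E_5$-$E$-algebra. By contrast, neither $4$ nor $u_1^3$ can vanish in a non-trivial $K(2)$-local $\E_4$-$E$-algebra.
\end{exm}

\begin{thebibliography}{99}

\bibitem{AHS} M. Ando, M. J. Hopkins, and N. P. Strickland, \emph{The sigma orientation is an $H_\infty$ map}, Amer. J. Math. 126 (2004).

\bibitem{ACB} O. Antol\'in-Camarena and T. Barthel, \emph{A simple universal property of Thom ring spectra}, J. Topol. 12 (2019).

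\bibitem{BR} M. Behrens and C. Rezk, \emph{The Bousfield--Kuhn functor and topological Andr\'e--Quillen cohomology}, Invent. Math. 220 (2020).

\bibitem{Bousfield} A. K. Bousfield, \emph{On $\lambda$-rings and the $K$-theory of infinite loop spaces}, $K$-Theory 10 (1996).

\bibitem{BHK} L. Brantner, J. Hahn, and B. Knudsen, \emph{The Lubin--Tate theory of configuration spaces: I}, J. Topol. 17 (2024).

\bibitem{Burklund} R. Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem{BSY} R. Burklund, T. M. Schlank, and A. Yuan, \emph{The Chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem{CMN} F. R. Cohen, J. C. Moore, and J. A. Neisendorfer, \emph{The double suspension and exponents of the homotopy groups of spheres}, Ann. of Math. 110 (1979).

\bibitem{DHS} E. S. Devinatz, M. J. Hopkins, and J. H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988); M. J. Hopkins and J. H. Smith, \emph{II}, Ann. of Math. 148 (1998).

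\bibitem{Hahn} J. Hahn, \emph{Nilpotence in $\E_n$-algebras}, arXiv:1707.00956.

\bibitem{HS} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem{Kuhn} N. J. Kuhn, \emph{The McCord model for the tensor product of a space and a commutative ring spectrum}, Progr. Math. 215, Birkh\"auser, 2004.

\bibitem{MNN} A. Mathew, N. Naumann, and J. Noel, \emph{On a nilpotence conjecture of J. P. May}, J. Topol. 8 (2015).

\bibitem{MM} J. W. Milnor and J. C. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem{MS} J. C. Moore and L. Smith, \emph{Hopf algebras and multiplicative fibrations I, II}, Amer. J. Math. 90 (1968).

\bibitem{Nishida} G. Nishida, \emph{The nilpotency of elements of the stable homotopy groups of spheres}, J. Math. Soc. Japan 25 (1973).

\bibitem{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).

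\bibitem{RezkTwo} C. Rezk, \emph{Power operations for Morava $E$-theory of height $2$ at the prime $2$}, arXiv:0812.1320.

\bibitem{RezkCong} C. Rezk, \emph{The congruence criterion for power operations in Morava $E$-theory}, Homology Homotopy Appl. 11 (2009).

\bibitem{RezkKoszul} C. Rezk, \emph{Rings of power operations for Morava $E$-theories are Koszul}, arXiv:1204.4831.

\bibitem{RezkWitt} C. Rezk, \emph{The Witt filtration of Lubin--Tate deformation rings}, arXiv:2603.12490.

\bibitem{RezkCofree} C. Rezk, \emph{Cofreeness of the Lubin--Tate deformation ring}, arXiv:2603.12492.

\bibitem{Strickland} N. P. Strickland, \emph{Morava $E$-theory of symmetric groups}, Topology 37 (1998).

\bibitem{Taccani} A. Taccani, \emph{Integral trace duality and the Witt filtration on Lubin--Tate space}, arXiv:2610.18246.

\end{thebibliography}

\end{document}
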